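\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}

\begin{document}
\title[Hamiltonian systems in half-spaces]{On Hamiltonian systems in half-spaces with nearly critical exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lane-Emden systems; Critical hyperbola; Half-space; Liouville theorems; Positive solutions.}
\subjclass[2020]{35J47, 35B33, 35B53, 35B09.}

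\begin{abstract}
We study the Dirichlet problem for the Lane-Emden system in a half-space of $\R^N$. For all exponents $p,q>1$, this problem has no positive solution that is bounded on strips, and it has been expected to have no positive solution at all. We show that this Liouville property is false in every dimension $N\geq 6$. Positive classical solutions with polynomial growth exist whenever $(p,q)$ lies slightly above an explicit arc of the critical hyperbola of a dimension $n$ with $5\leq n\leq N-1$. In particular, the scalar equation $-\Delta u=u^p$ has a positive solution in a half-space, vanishing on the boundary, for $p$ slightly larger than $(n+2)/(n-2)$.
\end{abstract}

\maketitle

\section{Introduction}

In their 1981 paper on a priori bounds \cite{GS}, Gidas and Spruck were led to the problem
\begin{equation}\label{eq:LE}
-\Delta u=u^p,\ \ u>0\ \ \text{in}\ \ \R^N_+,\qquad u=0\ \ \text{on}\ \ \partial\R^N_+,
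\end{equation}
where $\R^N_+=\{x_N>0\}$, and proved that it has no solution for $1<p\leq\frac{N+2}{N-2}$. In the whole space, positive solutions appear as soon as $p$ reaches the Sobolev exponent. For the half-space, the later results suggested that they never appear. Bounded solutions of \eqref{eq:LE} were excluded in growing ranges of $p$ by Dancer \cite{Da} and Farina \cite{Fa}, and for all $p>1$ by Chen, Lin and Zou \cite{CLZ}. Dupaigne, Sirakov and Souplet \cite{DSS} then excluded, for all $p>1$, the solutions that are monotone in $x_N$, and therefore those that are bounded on every strip $\{0<x_N<R\}$.

For Hamiltonian systems the Sobolev exponent of $\R^n$ is replaced by the critical hyperbola
\begin{equation}\label{eq:HC}
\frac1{p+1}+\frac1{q+1}=\frac{n-2}{n}
\end{equation}
of Mitidieri \cite{Mi} and van der Vorst \cite{vdV}. On it, the Lane-Emden system has no positive Dirichlet solution in a bounded starshaped domain. Following Brezis and Nirenberg \cite{BN}, Hulshof et al.\ \cite{HMV} and Guimar\~aes and dos Santos \cite{GdS} showed that lower order terms restore existence. The other model domain for the Dirichlet problem, which arises from blow-up at the boundary, is the half-space:
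\begin{equation}\tag{HS}\label{HS}
\left\{\begin{array}{ll}
-\Delta u=v^p&\text{in }\R^N_+,\\
-\Delta v=u^q&\text{in }\R^N_+,\\
u=v=0&\text{on }\partial\R^N_+,
\end{array}\right.\qquad p,q>1.
\end{equation}
Below the critical hyperbola of dimension $N$, the method of \cite{PQS} reduces nonexistence for \eqref{HS} to the Lane-Emden conjecture, whose proof has been announced in \cite{OA}. With no restriction on the exponents, there is no positive solution that is bounded \cite{CLZ}, bounded on strips \cite{LS1}, or stable outside a compact set \cite{CHZ}. Monotone solutions are treated in \cite{LS2}. These works leave three questions.
\begin{itemize}
\item[a)] Is the Liouville property for \eqref{eq:LE} and \eqref{HS} true with no additional hypothesis?
\item[b)] Can boundedness on strips at least be replaced by polynomial growth?
\item[c)] Do critical exponents play any role in the half-space?
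\end{itemize}
The answers to a) and b) are negative. As for c), solutions appear next to the critical hyperbolas of lower dimensions. Our main result is the following.

\begin{theorem}\label{theo1}
Let $n\geq5$ and let $(p_0,q_0)$ be a point of \eqref{eq:HC} with $p_0,q_0>\frac{n-1}{n-3}$. If $(p,q)$ is close enough to $(p_0,q_0)$ and
\begin{equation}\label{eq:above}
\frac1{p+1}+\frac1{q+1}<\frac{n-2}{n},
\end{equation}
then, for every $N\geq n+1$, \eqref{HS} has a solution $u,v\in C^2(\overline{\R^N_+})$ which is positive in $\R^N_+$. Both components have at most polynomial growth, are bounded outside the strip $\{\frac12<x_N<\frac32\}$, and tend to zero uniformly as $x_N\to\infty$. If $p=q$, then $u=v$.
\end{theorem}

The diagonal point of \eqref{eq:HC} satisfies the hypothesis for every $n\geq5$. Hence we obtain:

\begin{cor}
For each $n\geq5$ there is $\epsilon_n>0$ such that \eqref{eq:LE} has a classical solution with polynomial growth whenever $N\geq n+1$ and $\frac{n+2}{n-2}<p<\frac{n+2}{n-2}+\epsilon_n$. In particular, \eqref{eq:LE} has a solution in every dimension $N\geq6$ for $p$ slightly larger than $7/3$.
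\end{cor}

To our knowledge these are the first positive solutions of \eqref{eq:LE} or \eqref{HS}, in any dimension and for any exponents. They show that boundedness on strips cannot be removed from the theorems of \cite{DSS,LS1}.

Let us describe the solutions for $N=n+1$. They are invariant under rotations of two tangential variables, and they concentrate on infinitely many concentric circles at height close to $1$, with radii tending to infinity. Across each circle the profile is a ground state of the critical system in $\R^n$. Each ring tends to shrink and is held by the attraction of the larger ones, so the tension of the chain at the $j$-th ring is roughly $j$. Under \eqref{eq:above}, the attraction also fixes the thickness of a ring in proportion to the adjacent gaps, and a larger tension means smaller gaps. The rings thus become thinner so fast that the boundary repels the whole chain with a finite force. A chain whose tension tends to infinity carries this load with a very small slope, and stays at bounded height.

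Several of our tools are borrowed. Attraction between bubbles was used to balance a slightly supercritical exponent by del Pino, Felmer and Musso \cite{DFM}. Concentration on spheres near the critical exponent of a lower dimension appears in \cite{ACP}, and multi-bubble solutions of Lane-Emden systems in \cite{KP}. Solutions with infinitely many bumps were built in \cite{Ma,LWX}. Our weighted norms follow Wei and Yan \cite{WY}, and the use of Pohozaev identities as reduced equations follows \cite{PWY}. We write these identities with the Green kernel, as is also done in \cite{OA}. The new ingredients are the chain with unbounded tension, the convex problem that determines it up to its free end, and the control of its height.

\medskip
\noindent\textbf{Open problems.} Theorem \ref{theo1} covers only thin regions of exponents.
\begin{enumerate}
\item Describe the set of all $(p,q)$ for which \eqref{HS} has a positive solution.
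\item Decide whether this set reaches the critical hyperbola of dimension $N$ itself.
\end{enumerate}
\medskip

In Section \ref{sec:chain} we write \eqref{HS} as an integral system and solve it, up to three multipliers for each ring. In Section \ref{sec:balance} we choose the chain so that all multipliers vanish, and prove Theorem \ref{theo1}. The estimates used in these two sections are collected in Section \ref{app}.

\section{Integral approach and the chain of bubbles}\label{sec:chain}

It suffices to treat $N=n+1$, since we may add tangential variables on which the solution does not depend. Set
\[
a=\frac n{p_0+1},\qquad b=\frac n{q_0+1},\qquad m_0=\min\{a,b\}.
\]
Then $a+b=n-2$ and $a,b<\frac{n(n-3)}{2(n-2)}<n-3$, so $m_0>1$. Also set
\[
\alpha=\frac{2(p+1)}{pq-1},\qquad \beta=\frac{2(q+1)}{pq-1},\qquad \e=n-2-\alpha-\beta .
\]
We have $p\beta=\alpha+2$, $q\alpha=\beta+2$ and $(p+1)\beta=(q+1)\alpha=n-\e$. Condition \eqref{eq:above} means $\e>0$, and $(\alpha,\beta,\e)\to(b,a,0)$ as $(p,q)\to(p_0,q_0)$. Because $1+(n-3)\min\{p_0,q_0\}>n$, we can fix $\tau>1$ and $\nu,\gamma\in(0,\frac12)$ such that
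\begin{equation}\label{eq:exp}
\tau+\gamma<m_0,\qquad \tau+(n-2-\tau)\min\Big\{p_0-\frac\gamma a,\ q_0-\frac\gamma b\Big\}>n+2\nu .
\end{equation}
In particular, $(n-2)\min\{p,q\}>n+2\nu$ for $(p,q)$ near $(p_0,q_0)$.

The symbol $o(1)$ refers to the limit $(p,q)\to(p_0,q_0)$ under \eqref{eq:above}. It is uniform in all indices and in the parameter $\xi$ introduced below, while auxiliary numbers $R$ and $L$ are kept fixed. Constants $c,C>0$ are independent of all these quantities. Every estimate for one component has a twin for the other one, which we use without comment. All functions on $\R^n$ are even in each of $x_2,\dots,x_{n-1}$. We write $\br y=1+|y|$ and denote the fundamental solution of $-\Delta$ in $\R^n$ by $\Gamma(y)=c_n|y|^{2-n}$. We often use the elementary bound
\begin{equation}\label{eq:conv}
\int_{\R^n}|y-y'|^{2-n+\kappa}\br{y'}^{-n-\nu'}dy'\leq C\br y^{2-n+\kappa},\qquad \nu'>0,\ \ -1\leq\kappa<1 .
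\end{equation}

Let $(U,V)$ be a positive, radially decreasing ground state \cite{Li} of
\[
-\Delta U=V^{p_0},\qquad -\Delta V=U^{q_0}\qquad\text{in }\R^n .
\]
Since $p_0,q_0>\frac n{n-2}$, we have $U,V\leq C\br y^{2-n}$ by \cite{HV}. Thus $U=\Gamma*V^{p_0}$ and $V=\Gamma*U^{q_0}$. Put
\[
A=\int V^{p_0},\qquad B=\int U^{q_0},\qquad E=\frac2n\int U^{q_0+1}=\frac2n\int V^{p_0+1},
\]
and let $(U_0,V_0)=(y\cdot\nabla U+bU,\,y\cdot\nabla V+aV)$ and $(U_m,V_m)=(\partial_mU,\partial_mV)$ for $1\leq m\leq n$. Frank, Kim and Pistoia \cite{FKP} proved that these $n+1$ pairs span the solutions in $\dot W^{2,\frac{p_0+1}{p_0}}\times\dot W^{2,\frac{q_0+1}{q_0}}$ of the system linearized at $(U,V)$. Only $m\in\{0,1,n\}$ is compatible with our symmetry, and from now on $m$ ranges over this set when it labels these pairs.

Fix $\zeta_m\in C_c^\infty(B_1)$ with $\int\zeta_mV_l=1$ for $l=m$ and $\int\zeta_mV_l=0$ otherwise. We take $\zeta_0$ radial, and $\zeta_m$ equal to $y_m$ times a radial function for $m=1,n$. Let $X$ be the space of pairs $(\phi,\psi)$ with finite norm $\sup\br y^{n+\nu}\max\{|\phi|,|\psi|\}$. On $X$ define
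\begin{gather*}
\mathcal L(\phi,\psi)=\big(p_0V^{p_0-1}\Gamma*\psi,\ q_0U^{q_0-1}\Gamma*\phi\big),\qquad
\Pi(\phi,\psi)=\sum_m\Big(\int\phi\,V^{1-p_0}\zeta_m\Big)(\zeta_m,0),\\
M=\mathcal L+\Pi,\qquad M_R=1_{B_R}M1_{B_R}.
\end{gather*}

\begin{lem}\label{lem:lin}
For large $R$, $I-M_R$ is invertible on $X$, and the inverse is bounded independently of $R$.
\end{lem}
\begin{proof}
By \eqref{eq:conv}, $M$ maps the unit ball of $X$ to an equicontinuous family bounded by $C\br y^{-n-2\nu}$. So $M$ is compact. Using \eqref{eq:conv} with $\nu'=\nu/2$ we also get $\|M-M_R\|\leq CR^{-\nu/2}$. It remains to see that $I-M$ is injective. The functionals $(\phi,\psi)\mapsto\int(\phi V_m+\psi U_m)$ vanish on the range of $I-\mathcal L$. Applying them to $(I-\mathcal L)(\phi,\psi)=\Pi(\phi,\psi)$ gives $\int\phi V^{1-p_0}\zeta_m=0$ for each $m$. Hence $(\Gamma*\phi,\Gamma*\psi)$ solves the linearized system and equals $\sum_m\kappa_m(U_m,V_m)$. Then $\phi=p_0V^{p_0-1}\sum_m\kappa_mV_m$, and the vanishing of the three integrals gives $\kappa_m=0$.
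\end{proof}

We now use the rotations. A point $x$ of $D=\{x\in\R^n:x_1>0,\ x_n>-1\}$ stands for the circle
\[
\{(x_1\cos\vartheta,\,x_1\sin\vartheta,\,x_2,\dots,x_{n-1},\,x_n+1):\vartheta\in\R\}\subset\R^{n+1}_+ .
\]
On invariant functions, the Green operator of $\R^{n+1}_+$ is $f\mapsto\int_DK(\cdot,y)f(y)\,y_1dy$, where
\begin{gather*}
K(x,y)=H(x_1y_1,|x-y|)-H(x_1y_1,|x-y^*|),\qquad y^*=(y_1,\dots,y_{n-1},-2-y_n),\\
H(\sigma,r)=c_{n+1}\int_{-\pi}^{\pi}\Big(r^2+4\sigma\sin^2\frac\vartheta2\Big)^{\frac{1-n}2}d\vartheta .
\end{gather*}
We set $K=0$ outside $D\times D$.

The chain is described by a sequence $\xi=(\lambda_j,t_j,z_j)_{j\geq1}$. We call $\xi$ \emph{admissible} if
\[
|\lambda_j|\leq C_0,\qquad C_0^{-1}\leq t_j\leq C_0,\qquad |z_j|\leq1 .
\]
The constant $C_0$ is chosen in Section \ref{sec:balance}, independently of $(p,q)$. Define $\mu>0$ by $c_nAB\mu^{n-2}=E\e$, and put
\[
s_1=0,\quad s_{j+1}=s_j+\frac{t_j}j,\quad \rho_j=e^{\e s_j},\quad \ell_j=\frac{\e\rho_j}j,\quad \delta_j=\mu e^{\lambda_j}\ell_j,\quad P_j=\rho_je_1 .
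\]
Thus $\rho_j$ is the radius of the $j$-th ring and $\delta_j$ is its thickness. For small $\e$ the sequence $\ell_j$ decreases, and
\begin{equation}\label{eq:geom}
j^{\e/C_0}\leq\rho_j\leq j^{2C_0\e},\qquad \rho_{j+1}-\rho_j=(1+O(\e))\,t_j\ell_j,\qquad \sum_j\ell_j^\theta\leq C\e^\theta
\end{equation}
for $\theta$ in a compact subset of $(1,\infty)$.

The heights are encoded in a continuous function $h$. It vanishes on $(-\infty,\rho_1]$, is constant on the two outer thirds of each $[\rho_j,\rho_{j+1}]$, is affine on the middle third, and satisfies
\[
h(\rho_{j+1})-h(\rho_j)=\ell_j^{1+\gamma}z_j .
\]
So $|h|\leq C\e$, and $|h'|\leq C\ell_j^\gamma$ on $[\rho_j,\rho_{j+1}]$. The shear $\Phi(x)=x+h(x_1)e_n$ preserves $x_1$ and the volume, and changes distances by a factor $1+o(1)$. It is a translation on $B(P_j,2c_0\ell_j)$, where $c_0=1/(8C_0)$. The rings will pass through the points $\Phi(P_j)$. We work in the straightened coordinates, with the kernels
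\[
k_h(x,y)=y_1K(\Phi x,\Phi y),\qquad k_0(x,y)=y_1H(x_1y_1,|x-y|),
\]
both extended by zero when $x_1\leq0$ or $y_1\leq0$. The kernel $k_0$ corresponds to a flat chain in the whole space.

Let $\br x_j=1+|x-P_j|/\delta_j$ and $B_j^R=B(P_j,R\delta_j)$. Define
\[
\Sigma[\theta,m]=\sum_j\delta_j^{-\theta}\br x_j^{-m},\qquad F_j=\delta_j^{-\alpha-2}\br x_j^{-n-\nu},\qquad G_j=\delta_j^{-\beta-2}\br x_j^{-n-\nu}.
\]
Note that $\int F_j=C\delta_j^{\beta+\e}$ and $\int G_j=C\delta_j^{\alpha+\e}$. For $\kappa\in\{0,\gamma\}$ set
\[
F^\kappa=\sum_j\delta_j^\kappa F_j,\qquad G^\kappa=\sum_j\delta_j^\kappa G_j,\qquad \|(f,g)\|_\kappa=\sup\max\Big\{\frac{|f|}{F^\kappa},\frac{|g|}{G^\kappa}\Big\},
\]
and write $F=F^0$, $G=G^0$. Our unknowns are the sources $(f,g)$ of $(u,v)$. Their first approximation is
\[
\mathbf f^0=\sum_j\cR_j(V^{p_0},U^{q_0}),\qquad \cR_j(\phi,\psi)(x)=\big(\delta_j^{-\alpha-2}\phi,\ \delta_j^{-\beta-2}\psi\big)\Big(\frac{x-P_j}{\delta_j}\Big).
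\]

\begin{prop}\label{prop:red}
For $(p,q)$ close to $(p_0,q_0)$ and every admissible $\xi$, there are a pair $(f,g)$ and numbers $c_{jm}$ such that $u=\int k_h(\cdot,y)f(y)dy$ and $v=\int k_h(\cdot,y)g(y)dy$ satisfy
\begin{equation}\label{eq:mod}
f=v_+^p+\sum_{j,m}c_{jm}\,\delta_j^{-\alpha-2}\zeta_m\Big(\frac{x-P_j}{\delta_j}\Big),\qquad g=u_+^q .
\end{equation}
Moreover:
\begin{enumerate}[\rm(i)]
\item $\|(f,g)-\mathbf f^0\|_0=o(1)$ and $c_{jm}=o(1)$.
\item There is a pair $(\tilde f,\tilde g)$, even in $x_n$, with $\|(\tilde f,\tilde g)\|_0+\|(f-\tilde f,g-\tilde g)\|_\gamma\leq C$.
\item Each $c_{jm}$, and the restriction of $v$ to each $B_j^1$, rescaled to $B_1$ and viewed in $L^1(B_1)$, depend continuously on $\xi$ for the product topology.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k\in\{k_0,k_h\}$ and $\mathcal N(f,g)=\big((\int kg)_+^p,(\int kf)_+^q\big)$. We look for $(f,g)=\mathbf f^0+\varphi$, where $\varphi$ is a fixed point of
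\[
\cS(\varphi)=\mathcal N(\mathbf f^0+\varphi)-\mathbf f^0+\sum_j\cR_j\Pi\cR_j^{-1}\varphi .
\]
For $k=k_h$ this gives \eqref{eq:mod}, with $|c_{jm}|\leq C\|\varphi\|_0$.

\smallskip\noindent\textbf{Step 1.} Fix a large $R$. For $(p,q)$ close to $(p_0,q_0)$ the balls $B_j^R$ are disjoint, and Lemma \ref{lem:weights}(b) gives $\delta_j^\kappa F_j\leq F^\kappa\leq2\delta_j^\kappa F_j$ on $B_j^R$. The operator $\cM=\sum_j\cR_jM_R\cR_j^{-1}$ acts on each ball separately and vanishes outside them. By Lemma \ref{lem:lin}, $(I-\cM)^{-1}$ is bounded in both norms $\|\cdot\|_\kappa$ by a constant $C_1$ independent of $R$.

\smallskip\noindent\textbf{Step 2.} We can choose first $R$, then $\eta>0$, and then a neighbourhood of $(p_0,q_0)$, so that
\begin{equation}\label{eq:lip}
\|\cS(\varphi)-\cS(\varphi')-\cM(\varphi-\varphi')\|_\kappa\leq\frac1{2C_1}\|\varphi-\varphi'\|_\kappa\quad\text{if }\ \|\varphi\|_0,\|\varphi'\|_0\leq\eta .
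\end{equation}
The terms containing $\Pi$ cancel. Put $d=\|\varphi-\varphi'\|_\kappa$. Outside the balls $B_j^R$, Lemma \ref{lem:pot} and \eqref{eq:holder1} bound the first component by
\[
Cd\,\Sigma[\beta,n-2]^{p-1}\,\Sigma[\beta-\kappa,n-2-\kappa]\leq Cd\,\Sigma[\alpha+2-\kappa,n+2\nu]\leq CR^{-\nu}d\,F^\kappa .
\]
On $B_j^R$ we rescale and divide by $\delta_j^\kappa$. Let $\hat\psi$ be the rescaled second component of $\varphi-\varphi'$. By the mean value theorem and Lemma \ref{lem:local}, the first component of the difference of the two values of $\mathcal N$ is
\[
p\,\big(V+O(\eta)+o(1)\big)^{p-1}\Big[\Gamma*(1_{B_R}\hat\psi)+d\,O\big(R^{-\nu/2}\br y^{2-n}\big)+d\,o(1)\Big].
\]
This differs from $p_0V^{p_0-1}\Gamma*(1_{B_R}\hat\psi)$ by at most $CR^{-\nu/2}d\br y^{-n-\nu}$, plus $d$ times a quantity that tends to zero, for fixed $R$, as $\eta\to0$ and $(p,q)\to(p_0,q_0)$. This proves \eqref{eq:lip}.

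\smallskip\noindent\textbf{Step 3.} We have $\|\cS(0)\|_0=o(1)$. Indeed, for any $R'$, the bounds above give $|\cS(0)|\leq C(R')^{-\nu}(F,G)$ outside the balls $B_j^{R'}$. Inside them, both rescaled pairs $\mathcal N(\mathbf f^0)$ and $\mathbf f^0$ tend uniformly to $(V^{p_0},U^{q_0})$.

Therefore $\mathcal T=(I-\cM)^{-1}(\cS-\cM)$ maps the ball $\|\varphi\|_0\leq\eta$ into itself and is a $\frac12$-contraction there for both norms. Its unique fixed point satisfies $\|\varphi\|_0=o(1)$, which proves (i).

Let $\tilde\varphi$ be the fixed point for $k=k_0$, and put $(\tilde f,\tilde g)=\mathbf f^0+\tilde\varphi$. It is even in $x_n$ by uniqueness. For the map $\mathcal T$ associated with $k_h$, the second estimate of Lemma \ref{lem:pot} and \eqref{eq:holder1} give $\|\mathcal T\tilde\varphi-\tilde\varphi\|_\gamma\leq C$. Iterating $\mathcal T$ from $\tilde\varphi$ yields (ii).

For (iii), fix $(p,q)$ and let the parameters converge coordinatewise. Then each $P_j$ and $\delta_j$ converges, and $h$ converges locally uniformly. The weights $F,G$ are locally bounded and integrable, uniformly in $\xi$, and $k_h\leq C\Gamma(x-y)$. Also $(I-M_R)^{-1}=I+(I-M_R)^{-1}M_R$, and $M_R$ turns bounded $L^1$-convergent sequences into uniformly convergent ones. By induction and dominated convergence, each iterate $\mathcal T^i(0)$ is continuous in $\xi$ with values in $L^1_{\rm loc}$. The iterates converge uniformly with respect to $\xi$, and (iii) follows.
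\end{proof}

By (i) and Lemma \ref{lem:local}, locally uniformly in $y$,
\begin{equation}\label{eq:profile}
\big(\delta_j^\alpha u,\ \delta_j^\beta v,\ \delta_j^{\alpha+2}f,\ \delta_j^{\beta+2}g\big)(P_j+\delta_jy)=(U,V,V^{p_0},U^{q_0})(y)+o(1).
\end{equation}
In particular $f>0$ on each $B_j^1$. So $f,g\geq0$ everywhere, and $u,v>0$ in $\Phi^{-1}(D)$. Moreover, by \eqref{eq:conv} and \eqref{eq:holder1},
\begin{equation}\label{eq:bounds}
f+v^p\leq CF,\qquad g\leq CG,\qquad u\leq C\Sigma[\alpha,n-2],\qquad v\leq C\Sigma[\beta,n-2].
\end{equation}

\section{Balancing conditions}\label{sec:balance}

We denote composition with $\Phi^{-1}$ by a bar. Thus $\bar u$ and $\bar v$ represent the Green potentials of $\bar f$ and $\bar g$ in $\R^{n+1}_+$. They are of class $C^1$, because the sources are locally bounded. Put $\rho_J^+=\frac12(\rho_J+\rho_{J+1})$, $a'=\frac n{p+1}$ and $b'=n-2-a'$. With $Y=x-\Phi(P_j)$, consider the Pohozaev integrals
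\begin{align*}
\cP^0_j&=\int_{|Y|<c_0\ell_j}\big[(\bar f-\bar v^p)(Y\cdot\nabla\bar v+a'\bar v)+(\bar g-\bar u^q)(Y\cdot\nabla\bar u+b'\bar u)\big]x_1\,dx,\\
\cP^m_J&=\int_{D\cap\{x_1<\rho_J^+\}}\big[(\bar f-\bar v^p)\partial_m\bar v+(\bar g-\bar u^q)\partial_m\bar u\big]x_1\,dx,\qquad m=1,n.
\end{align*}
The last two involve all of the first $J$ rings. This is essential, since the forces among these rings then cancel exactly.

\begin{lem}\label{lem:mult}
Each of these integrals is continuous in $\xi$ for the product topology. If all of them vanish, then all $c_{jm}$ vanish.
\end{lem}
\begin{proof}
Insert \eqref{eq:mod} and move the derivatives onto $\zeta_m$. Continuity follows from Proposition \ref{prop:red}(iii). With $\cP^m_0=0$, \eqref{eq:profile} and the choice of $\zeta_m$ give
\[
\big(\cP^0_j,\ \delta_j(\cP^1_j-\cP^1_{j-1}),\ \delta_j(\cP^n_j-\cP^n_{j-1})\big)=\rho_j\delta_j^\e\,(I+o(1))\,(c_{j0},c_{j1},c_{jn}). \qedhere
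\]
\end{proof}

The leading terms of the Pohozaev integrals do not depend on $(p,q)$. For $i<j$ define
\[
w_{ij}=w_{ji}=\frac{(e^{\lambda_i}/i)^a(e^{\lambda_j}/j)^b+(e^{\lambda_i}/i)^b(e^{\lambda_j}/j)^a}{(s_j-s_i)^{n-2}},\qquad
\theta^l_{ij}=\frac1{l\,(s_j-s_i)}\quad\text{for } i\leq l<j,
\]
and $\theta^l_{ij}=0$ for other $l$. We call $(i,j)$ a \emph{bond}. The formal energy
\[
\cH(\lambda,t)=\sum_{i<j}w_{ij}+\sum_j(t_j-\lambda_j)
\]
diverges, but its partial derivatives are well defined:
\[
\partial_{\lambda_j}\cH=\sum_{i\neq j}\partial_{\lambda_j}w_{ij}-1,\qquad \partial_{t_J}\cH=1-(n-2)\sum_{i<j}w_{ij}\theta^J_{ij}.
\]
We also set
\[
\cB_{kl}=(n-2)\sum_{i<j}w_{ij}\theta^k_{ij}\theta^l_{ij},\qquad \cB^\gamma_{kl}=(k/l)^\gamma\cB_{kl}.
\]

\begin{prop}\label{prop:exp}
Uniformly in the indices and in admissible $\xi$,
\[
\frac{\cP^0_j}{\e E\rho_j\delta_j^\e}=\partial_{\lambda_j}\cH+o(1),\qquad
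-\frac{\cP^1_J}{EJ\delta_J^\e}=\partial_{t_J}\cH+o(1),\qquad
\frac{\cP^n_J}{EJ\delta_J^\e\ell_J^\gamma}=(\cB^\gamma z)_J+o(1).
\]
\end{prop}
\begin{proof}
See Section \ref{sec:exp}.
\end{proof}

We solve the limit equations in two lemmas. The first one uses the following theorem of Jaffard \cite{Ja}. If a matrix indexed by the positive integers is invertible on $\ell^2$, and its entries are bounded by $C(1+|k-l|)^{-m_0}$ with $m_0>1$, then its inverse satisfies a bound of the same form.

\begin{lem}\label{lem:hess}
Let $(\lambda,t)$ be admissible.
\begin{enumerate}[\rm(a)]
\item The bonds with $j-i>L$ contribute at most $CL^{1-m_0}$ to each component of $\nabla\cH$ and of $\cB^\gamma z$, when $\|z\|_\infty\leq1$.
\item $D^2\cH$ and $\cB^\gamma$ are bounded operators on $\ell^\infty$, Lipschitz continuous in $(\lambda,t)\in\ell^\infty$. They are invertible, and the inverses are matrices with uniformly summable rows.
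\end{enumerate}
\end{lem}
\begin{proof}
We have $s_j-s_i\geq c(j-i)/j$ and, for $i\leq l<j$, $s_j-s_i\geq c(l+1-i)/l$. Together with \eqref{eq:logsum} this gives
\begin{equation}\label{eq:w}
w_{ij}\leq C(\theta^i_{ij})^{m_0}(j-i)^{-m_0},\qquad \theta^l_{ij}\leq\frac C{l+1-i},\qquad \sum_{i<j}(\theta^i_{ij})^{m_0}\leq C\ \text{ for each }j .
\end{equation}
Moreover $\sum_l\theta^l_{ij}\leq C$, and $\theta^i_{ij}$ decreases in $j$. Part (a) is immediate for $\partial_{\lambda_j}\cH$. For the other two sums, $(J/i)^\gamma\theta^J_{ij}\leq C$ gives the bound
\[
C\sum_{i\leq J}(\theta^i_{i,J+1})^{m_0}\sum_{j>i+L}(j-i)^{-m_0}\leq CL^{1-m_0}.
\]

Differentiating $w_{ij}$ in $\lambda_i$ or $\lambda_j$ produces a bounded factor, and differentiating in $t_l$ produces a factor $O(\theta^l_{ij})$. By \eqref{eq:w}, for $k<l$ the entry $(\lambda_k,\lambda_l)$ of $D^2\cH$ is $O((l-k)^{-m_0})$, and the entry $(\lambda_k,\lambda_k)$ is bounded. The entries $(\lambda_k,t_l)$ with $k\leq l$, $(t_k,\lambda_l)$ with $k<l$, and $(t_k,t_l)$ with $k\leq l$ are bounded, respectively, by constants times
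\[
\sum_{j>l}\frac{(j-k)^{-m_0}}{l+1-k},\qquad \sum_{i\leq k}(\theta^i_{il})^{m_0}(l-k)^{-m_0},\qquad \sum_{i\leq k}(\theta^i_{i,l+1})^{m_0}\sum_{j>l}\frac{(j-i)^{-m_0}}{l+1-i}.
\]
The last expression also bounds $\cB_{kl}$. Hence all entries are $O((1+|k-l|)^{-m_0})$. A change of $(\lambda,t)$ of size $\eta$ in $\ell^\infty$ changes each term in these sums by a relative amount $O(\eta)$. Since $(k/l)^\gamma\leq(1+|k-l|)^\gamma$ and $m_0-\gamma>1$, boundedness and Lipschitz continuity follow.

Each $w_{ij}$ is a sum of two exponentials of convex functions. Its Hessian in a direction $(\dot\lambda,\dot t)$ is at least
\[
c\,w_{ij}\big[(a\dot\lambda_i+b\dot\lambda_j-(n-2)\Theta)^2+(b\dot\lambda_i+a\dot\lambda_j-(n-2)\Theta)^2+\Theta^2\big],\qquad \Theta=\sum_l\theta^l_{ij}\dot t_l,
\]
when $j-i\leq2$. For such bonds $w_{ij}\geq c$, so the Hessian is at least $c[(\dot\lambda_i+\dot\lambda_j)^2+\Theta^2]$. The three bonds of the triangle $\{j,j+1,j+2\}$ therefore have a Hessian bounded below by
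\begin{equation}\label{eq:tri}
c\,\big(\dot\lambda_j^2+\dot\lambda_{j+1}^2+\dot\lambda_{j+2}^2+\dot t_j^2+\dot t_{j+1}^2\big).
\end{equation}
Thus $D^2\cH\geq cI$ on $\ell^2$. The bonds $(j,j+1)$ alone give $\cB\geq cI$. We apply Jaffard's theorem to both matrices, listing the variables of $\cH$ in the order $\lambda_1,t_1,\lambda_2,t_2,\dots$. Finally, the inverse of $\cB^\gamma$ has entries $(k/l)^\gamma(\cB^{-1})_{kl}$.
\end{proof}

\begin{lem}\label{lem:crit}
There is a bounded sequence $(\lambda^*,t^*)$ with $\inf_jt_j^*>0$ and $\nabla\cH(\lambda^*,t^*)=0$.
\end{lem}
\begin{proof}
Let $\xi^0$ be the constant sequence $(\bar\lambda,1)$, where $2(n-2)e^{(n-2)\bar\lambda}\sum_{d\geq1}d^{2-n}=1$. We first check that
\begin{equation}\label{eq:res}
|\partial_{\lambda_k}\cH(\xi^0)|+|\partial_{t_k}\cH(\xi^0)|\leq C/k .
\end{equation}
For a bond with $j\leq2i$ and length $d=j-i$, up to relative errors $O(d/j)$,
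\[
w_{ij}=2e^{(n-2)\bar\lambda}d^{2-n},\qquad \partial_{\lambda_i}w_{ij}=\partial_{\lambda_j}w_{ij}=\tfrac{n-2}2w_{ij},\qquad \theta^l_{ij}=1/d .
\]
There are $d$ bonds of length $d$ with $i\leq k<j$ in the integer lattice. With these main terms, summed over all lattice bonds, both derivatives vanish by the choice of $\bar\lambda$. The errors add up to $O(1/k)$, because $\sum d^{3-n}<\infty$. The lattice bonds with $j>2i$ and $j\geq k$ have $d>k/2$ and account for $O(k^{3-n})$. The actual bonds with $j>2i$ satisfy $w_{ij}\leq C(ij)^{-m_0}$ and $\theta^k_{ij}\leq C/k$, and contribute $O(1/k)$. This proves \eqref{eq:res}.

For $\eta=(\eta_j)\in\ell^2(\mathbb N;\R^2)$ define
\[
\mathcal I(\eta)=\nabla\cH(\xi^0)\cdot\eta+\sum_{i<j}\big[w_{ij}(\xi^0+\eta)-w_{ij}(\xi^0)-\nabla w_{ij}(\xi^0)\cdot\eta\big],
\]
with $\mathcal I(\eta)=+\infty$ if $\xi^0+\eta$ has some $t_j\leq0$. Each bracket is convex and nonnegative, so $\mathcal I$ is convex and weakly lower semicontinuous. By \eqref{eq:tri} and convexity, the sum of the brackets is at least $2c\sum_j\min\{|\eta_j|,|\eta_j|^2\}$. Using \eqref{eq:res} and Young's inequality, we find $j_0$ such that
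\begin{equation}\label{eq:coer}
\mathcal I(\eta)\geq c\sum_j\min\{|\eta_j|,|\eta_j|^2\}-C\big(1+\max_{j\leq j_0}|\eta_j|\big).
\end{equation}

We claim that $\{\mathcal I\leq0\}$ is bounded in $\ell^2$. Otherwise it contains a sequence $\eta^k$ with $R_k=\max_{j\leq j_0}|\eta^k_j|\to\infty$. By \eqref{eq:coer}, the elements $\hat\eta^k=\eta^k/R_k$ satisfy $\sum_j\min\{|\hat\eta^k_j|,R_k|\hat\eta^k_j|^2\}\leq C$. A subsequence converges weakly in $\ell^2$ to some $\hat\eta=(\hat\lambda,\hat t)\neq0$, and $\hat\eta\in\ell^1$ by Fatou's lemma. Convexity and semicontinuity give $\mathcal I(T\hat\eta)\leq0$ for all $T>0$. In particular $\hat t_j\geq0$. Since $\hat\eta\in\ell^1$, we may rearrange the terms:
\[
0\geq\frac{\mathcal I(T\hat\eta)}T=\sum_{i<j}\frac{w_{ij}(\xi^0+T\hat\eta)-w_{ij}(\xi^0)}T+\sum_j(\hat t_j-\hat\lambda_j).
\]
As $T\to\infty$, each quotient increases to a limit in $[0,+\infty]$. If $\hat\lambda_i>0$, this limit is $+\infty$ for large $j$, because $\hat\lambda_j\to0$. By monotone convergence, all $\hat\lambda_i\leq0$ and $0\geq\sum_j(\hat t_j+|\hat\lambda_j|)$. This is a contradiction.

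So $\mathcal I$ has a minimizer $\eta^*$. The sequence $(\lambda^*,t^*)=\xi^0+\eta^*$ is bounded, with $t_j^*>0$ and $t^*_j\to1$. Varying one coordinate at a time gives $\nabla\cH(\lambda^*,t^*)=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{theo1}}]
Choose $C_0$ so that, for all small $\eta>0$, the set
\[
\mathcal Q=\{\xi:\ \|(\lambda,t)-(\lambda^*,t^*)\|_\infty\leq\eta,\ \|z\|_\infty\leq1\}
\]
consists of admissible sequences. It is convex, and compact for the product topology. Let $\cP(\xi)\in\ell^\infty$ be the sequence of all the left-hand sides in Proposition \ref{prop:exp}. Let $\mathcal J$ be the block diagonal operator with blocks $D^2\cH$ and $\cB^\gamma$, evaluated at $(\lambda^*,t^*)$. By Lemmas \ref{lem:mult} and \ref{lem:hess}, the map
\[
\xi\mapsto(\lambda',t',z')=\xi-\mathcal J^{-1}\cP(\xi)
\]
is continuous on $\mathcal Q$ for the product topology. By Proposition \ref{prop:exp} and Lemmas \ref{lem:hess} and \ref{lem:crit},
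\[
\|(\lambda',t')-(\lambda^*,t^*)\|_\infty\leq C\eta^2+o(1),\qquad \|z'\|_\infty\leq C\eta+o(1).
\]
We fix $\eta$ small and then take $(p,q)$ close to $(p_0,q_0)$. The map then sends $\mathcal Q$ into itself, and has a fixed point by the Schauder-Tychonoff theorem. There $\cP(\xi)=0$, so all $c_{jm}$ vanish by Lemma \ref{lem:mult}.

Hence $\bar u$ and $\bar v$ define positive functions in $\R^{n+1}_+$ which are the Green potentials of $\bar v^p$ and $\bar u^q$. Since $\rho_j\to\infty$, they are locally bounded up to the boundary. By elliptic regularity they belong to $C^2(\overline{\R^{n+1}_+})$ and solve \eqref{HS}.

By \eqref{eq:bounds} and \eqref{eq:geom}, $u+v\leq C|x_n|^{2-n}$. As $|h|\leq C\e$, this gives the bound outside the strip and the decay as $x_N\to\infty$. If $P_j$ is the centre nearest to $x$, then $u(x)\leq C\delta_j^{-\alpha}$ by Lemma \ref{lem:weights}(b). Here $j\leq1+|x|^{C_0/\e}$ and $\delta_j\geq c\mu\e/j$, so the growth is polynomial.

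Finally, let $p=q$. Then $|u-v|$ is a nonnegative subharmonic function in the half-space, dominated by the Green potential $u+v$. It therefore vanishes.
\end{proof}

\section{Appendix}\label{app}
\subsection{Some technical properties of the kernels and weights}

\begin{lem}\label{lem:H}
Let $\sigma=x_1y_1$, $r\geq|x_1-y_1|$ and $Q=-H_r/r>0$. Then
\begin{equation}\label{eq:H1}
H+\sigma|H_\sigma|+r^2Q+r^3|Q_r|\leq\frac{Cr^{2-n}}{\max\{x_1,y_1\}} .
\end{equation}
For $r\leq\sqrt\sigma$,
\begin{equation}\label{eq:H2}
(H,\ rH_r,\ \sigma H_\sigma)=c_n\sigma^{-1/2}r^{2-n}\Big[\big(1,\ 2-n,\ -\tfrac12\big)+O\big(r/\sqrt\sigma\big)\Big].
\end{equation}
\end{lem}
\begin{proof}
Differentiating under the integral shows that the left side of \eqref{eq:H1} is at most $CH$. We have $H\leq C\min\{r^{1-n},\sigma^{-1/2}r^{2-n}\}$ and $\max\{x_1,y_1\}\leq\sqrt\sigma+r$, which gives \eqref{eq:H1}. In the integrals for $H$ and $H_r$, replace $4\sin^2(\vartheta/2)$ by $\vartheta^2$ and $(-\pi,\pi)$ by $\R$. The relative error is $O(r^2/\sigma)$, and the new integral for $H$ equals $c_n\sigma^{-1/2}r^{2-n}$. The formula for $H_\sigma$ follows from the homogeneity relation $rH_r+2\sigma H_\sigma=(1-n)H$.
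\end{proof}

\begin{lem}\label{lem:weights}
\begin{enumerate}[\rm(a)]
\item For $i\neq j$ we have $|\rho_i-\rho_j|\geq c(\ell_i+\ell_j)$. There is a bounded function $\omega(L)$, tending to zero as $L\to\infty$, such that for all $j$ and $L\geq1$
\[
\sum_{i:\,|i-j|\geq L}\Big(\frac{\ell_i}{|\rho_i-\rho_j|}\Big)^\tau\leq\omega(L).
\]
\item If $P_j$ is a centre nearest to $x$, $\theta\geq0$ and $m-\theta\geq\tau$, then $\sum_{i\neq j}\delta_i^{-\theta}\br x_i^{-m}\leq C\mu^m\delta_j^{-\theta}$.
\item For $\kappa\in\{0,\gamma\}$,
\begin{align}
\Sigma[\beta,n-2]^{p-1}\,\Sigma[\beta-\kappa,n-2-\kappa]&\leq C\,\Sigma[\alpha+2-\kappa,n+2\nu],\label{eq:holder1}\\
F\,\Sigma[\beta,n-2]&\leq C\,\Sigma[n-\e,n+\tau].\label{eq:holder2}
\end{align}
\end{enumerate}
\end{lem}
\begin{proof}
(a) The first claim follows from \eqref{eq:geom}, since $\ell_j$ decreases. For $i>j$ we have $\rho_i-\rho_j\geq c(i-j)\ell_i$. For $i<j$ we have $\rho_j-\rho_i\geq\e\rho_i(s_j-s_i)$, so
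\[
\frac{\ell_i}{\rho_j-\rho_i}\leq\frac1{i(s_j-s_i)}\leq\frac C{i\log(j/i)} .
\]
Now, splitting the second sum below at $\sqrt j$,
\begin{equation}\label{eq:logsum}
i\log\frac ji\geq\frac{j-i}2\ \text{ for }\frac j2\leq i<j,\qquad \sum_{i<j/2}\Big(i\log\frac ji\Big)^{-\tau}\leq C(\log j)^{-\tau}+Cj^{\frac{1-\tau}2}.
\end{equation}
Terms with $i<j$ occur only when $j>L$, and (a) follows.

(b) We have $|x-P_i|\geq\frac12|\rho_i-\rho_j|\geq c\ell_j$. So the sum is at most $C\ell_j^{-\theta}\sum_{i\neq j}(\delta_i/|\rho_i-\rho_j|)^{m-\theta}\leq C\ell_j^{-\theta}\mu^{m-\theta}$.

(c) By (b), the numbers $\pi_j=\br x_j^{-\tau}$ have bounded sum. Put $A_j=\delta_j^{-\beta}\br x_j^{-(n-2-\tau)}$. Since $\beta\leq n-2-\tau$,
\[
\Sigma[\beta,n-2]=\sum\pi_jA_j,\qquad \Sigma[\beta-\kappa,n-2-\kappa]\leq\sum\pi_jA_j^{1-\kappa/\beta}.
\]
By H\"older's inequality, the left side of \eqref{eq:holder1} is at most $C\sum\pi_jA_j^{p-\kappa/\beta}$, and \eqref{eq:exp} gives the claim. Next take $A_j=\delta_j^{-1}\br x_j^{-n/(n-\e)}$. As $m_0>\tau$, for $(p,q)$ near $(p_0,q_0)$ we have $F\leq\sum\pi_jA_j^{\alpha+2}$ and $\Sigma[\beta,n-2]\leq\sum\pi_jA_j^\beta$. The product is at most $C\sum\pi_jA_j^{n-\e}$, which is \eqref{eq:holder2}.
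\end{proof}

\begin{lem}\label{lem:pot}
We have $0\leq k_0,k_h\leq C\Gamma(x-y)$. For $\kappa\in\{0,\gamma\}$,
\[
\int(k_0+k_h)\,G^\kappa dy\leq C\,\Sigma[\beta-\kappa,n-2],\qquad \int|k_h-k_0|\,G\,dy\leq C\,\Sigma[\beta-\gamma,n-2-\gamma].
\]
\end{lem}
\begin{proof}
The first two claims follow from \eqref{eq:H1} and \eqref{eq:conv}. Let $\mathfrak d(x)=\inf_j\delta_j\br x_j$, a $1$-Lipschitz function with $\mathfrak d(x_1e_1)\leq\mathfrak d(x)$. By construction $|h'(t)|\leq C\mathfrak d(te_1)^\gamma$. Hence
\begin{equation}\label{eq:slope}
|h(x_1)-h(y_1)|\leq C|x-y|\,\big(\mathfrak d(x_1e_1)+|x-y|\big)^\gamma .
\end{equation}
We claim that $|k_h-k_0|\leq C(\mathfrak d(x)+|x-y|)^\gamma\,\Gamma(x-y)$. This is clear if $\mathfrak d(x)+|x-y|\geq\frac14$. Otherwise $\Phi x$ and $\Phi y$ have last coordinate greater than $-\frac12$, so the image term in $k_h$ is bounded by a constant. The remaining difference is controlled by \eqref{eq:slope} and the bound on $H_r$ in \eqref{eq:H1}. This proves the claim. Integrate it against each $G_j$, using $\mathfrak d(x)\leq\delta_j\br x_j$ and \eqref{eq:conv}.
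\end{proof}

\begin{lem}\label{lem:local}
Let $k$ be a kernel with $|k|\leq C\Gamma(x-y)$. Suppose that $k=(\varkappa+o(1))\Gamma(x-y)$ on $B_j^R\times B_j^R$ for each fixed $R$, where $\varkappa$ is a constant. If $|g|\leq G^\kappa$ and $\hat g(y)=\delta_j^{\beta+2-\kappa}g(P_j+\delta_jy)$, then, for $|y|<R$,
\[
\delta_j^{\beta-\kappa}\int k(P_j+\delta_jy,y')g(y')\,dy'=\varkappa\,\Gamma*(1_{B_R}\hat g)(y)+O\big(R^{-\nu/2}\br y^{2-n}\big)+o(1).
\]
In particular, if $\|(f,g)-\mathbf f^0\|_0=o(1)$ and $\kappa=0$, the left side tends to $\varkappa V$ locally uniformly. The kernels $k_0$ and $k_h$ satisfy the hypothesis with $\varkappa=1$.
\end{lem}
\begin{proof}
The integral over $B_j^R$ gives the main term, up to $o(1)$. Outside this ball, $|g|\leq\delta_j^\kappa G_j1_{\R^n\setminus B_j^R}+\sum_{i\neq j}\delta_i^\kappa G_i$. The first part contributes $O(R^{-\nu/2}\br y^{2-n})$, by \eqref{eq:conv} with $\nu'=\nu/2$. The second contributes $O(\mu^{n-2})$, by \eqref{eq:conv} and Lemma \ref{lem:weights}(b). The particular case follows by letting $R\to\infty$. The last claim follows from \eqref{eq:H2}, since $\Phi$ is a translation on $B_j^R$ and the image term is bounded there.
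\end{proof}

\subsection{Expansion of the Pohozaev integrals}\label{sec:exp}

Fix $J$. Write $\rho^+=\rho_J^+$ and $D_i=|\rho_i-\rho^+|$. By Lemma \ref{lem:weights}(a), $D_i\geq c(\ell_i+\ell_J)$, and the series $\sum_i(\ell_i/D_i)^\tau$ is bounded, with uniformly small tails. After enlarging $\omega$, the indices outside $(J-L,J+L]$ contribute at most $\omega(L)$ to it. Let
\[
\cC=\{(x,y):0<x_1<\rho^+<y_1\},\qquad \cC_{L,R}=\bigcup_{J-L<i\leq J<j\leq J+L}B_i^R\times B_j^R .
\]

\begin{lem}\label{lem:cut}
For $\kappa\in\{0,\gamma\}$ let $\Omega_\kappa(x,y)=\rho^+|x-y|^{1-n}(\ell_J+|x-y|)^\kappa$. Then
\begin{align}
\iint_{\cC}\Omega_\kappa\,F(x)G(y)&\leq CJ\delta_J^\e\ell_J^\kappa,\label{eq:cut1}\\
\iint_{\cC\setminus\cC_{L,R}}\Omega_\kappa\,F(x)G(y)&\leq C\big(\omega(L)+R^{-\nu/2}\big)J\delta_J^\e\ell_J^\kappa,\label{eq:cut2}\\
\iint_{\cC}\Omega_0\big[F^\gamma(x)G(y)+F(x)G^\gamma(y)\big]&\leq C\mu^\gamma J\delta_J^\e\ell_J^\gamma .\label{eq:cut3}
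\end{align}
\end{lem}
\begin{proof}
We first show that, for all $i,j$,
\begin{equation}\label{eq:pair}
\iint_{\cC}\Omega_\kappa F_i(x)G_j(y)\leq C\rho^+\delta_i^{\beta+\e}\delta_j^{\alpha+\e}\max\{D_i,D_j\}^{1-n+\kappa}.
\end{equation}
Suppose that $D_i\geq D_j$; the other case is symmetric. Where $|x-P_i|\leq D_i/2$, we have $|x-y|\geq D_i/2$. Where $|x-P_i|>D_i/2$, we have $F_i\leq C\delta_i^{\beta+\e}D_i^{-n}$. Splitting according to whether $|x-y|<D_i/2$ or not, we see that the integral in $x$ is at most $C\rho^+\delta_i^{\beta+\e}D_i^{1-n+\kappa}$ for every $y$. This gives \eqref{eq:pair}. The same proof with $\nu/2$ in place of $\nu$ shows that the part where $x\notin B_i^R$ or $y\notin B_j^R$ gains a factor $R^{-\nu/2}$.

Since $\alpha+\beta+\e=n-2$, the right side of \eqref{eq:pair} is at most
\[
C\rho^+\mu^{n-2+\e}\ell_J^{\e-1+\kappa}\Big(\frac{\ell_i}{D_i}\Big)^{\beta+\e}\Big(\frac{\ell_j}{D_j}\Big)^{\alpha+\e}\leq CJ\delta_J^\e\ell_J^\kappa\Big(\frac{\ell_i}{D_i}\Big)^\tau\Big(\frac{\ell_j}{D_j}\Big)^\tau .
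\]
Summing gives \eqref{eq:cut1} and \eqref{eq:cut2}. For \eqref{eq:cut3}, use \eqref{eq:pair} with $\kappa=0$ and $\delta_i^\gamma+\delta_j^\gamma\leq C\mu^\gamma\max\{D_i,D_j\}^\gamma$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:exp}}]
We pull all integrals back by $\Phi$, and write
\[
\sigma=x_1y_1,\quad r=|\Phi x-\Phi y|,\quad r^*=|\Phi x-(\Phi y)^*|,\quad d\pi=\sigma\,[f(x)g(y)+g(x)f(y)]\,dx\,dy .
\]
The measure $\pi$ is symmetric and carried by $\Phi^{-1}(D)\times\Phi^{-1}(D)$, where $r^*\geq r=(1+o(1))|x-y|$. The integrals below converge absolutely. Indeed, $F$ and $G$ are integrable on $\R^n$ and bounded on $\{x_1<\rho^++1\}$, and \eqref{eq:H1} applies. In each step we keep only the balls of rescaled radius $R$ and the indices within distance $L$ of the given one. The normalized errors are $o(1)+O(R^{-\nu/2}+\omega(L)+L^{1-m_0})$, where the last term comes from Lemma \ref{lem:hess}(a). Since $R$ and $L$ are arbitrary, this suffices.

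For distinct $i,j$ within distance $L$ of $J$, the definitions give $\rho_i=(1+o(1))\rho_J$ and
\begin{gather}
\ell_i=(1+o(1))\frac{J\ell_J}i,\qquad \rho_j-\rho_i=(1+o(1))\,\e\rho_J(s_j-s_i),\notag\\
c_nAB\,\frac{\delta_i^{\beta+\e}\delta_j^{\alpha+\e}}{|\rho_j-\rho_i|^{n-2}}=(1+o(1))\,\e E\delta_J^\e\,\frac{(e^{\lambda_i}/i)^a(e^{\lambda_j}/j)^b}{|s_j-s_i|^{n-2}} .\label{eq:window}
\end{gather}
If moreover $i\leq J<j$, then \eqref{eq:H2}, \eqref{eq:profile} and \eqref{eq:window} yield
\begin{equation}\label{eq:bond}
(\rho_j-\rho_i)\iint_{B_i^R\times B_j^R}Q(\sigma,r)\,d\pi=\big(1+o(1)+O(R^{-\nu})\big)\,EJ\delta_J^\e\,(n-2)\,w_{ij}\theta^J_{ij}.
\end{equation}

\smallskip\noindent\textbf{Step 1. The radial force $\cP^1_J$.}
Let $\mathsf e=\frac{v^{p+1}}{p+1}+\frac{u^{q+1}}{q+1}$. We differentiate $K$ in the terms containing $\bar f,\bar g$, and integrate by parts in the others. The part of $\partial_{x_1}K$ that comes from $H_r$ is antisymmetric in $(x,y)$, so its integral over $\{x_1,y_1<\rho^+\}$ is zero. Thus $\cP^1_J=T_1+T_2-T_3$, where
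\begin{align*}
T_1&=\iint_{\cC}(y_1-x_1)\big[Q(\sigma,r)-Q(\sigma,r^*)\big]d\pi,\\
T_2&=\iint_{x_1<\rho^+}y_1\big[H_\sigma(\sigma,r)-H_\sigma(\sigma,r^*)\big]d\pi+\int_{x_1<\rho^+}\mathsf e\,dx,\qquad T_3=\rho^+\int_{x_1=\rho^+}\mathsf e .
\end{align*}

By \eqref{eq:H1}, $\sigma rQ(\sigma,r)\leq C\Omega_0$ on $\cC$, and the same bound holds with $r^*$. So \eqref{eq:cut2} reduces $T_1$ to $\cC_{L,R}$. There $r^*\geq1$, and the image term is negligible. By \eqref{eq:bond},
\[
T_1=EJ\delta_J^\e\Big((n-2)\sum_{i<j}w_{ij}\theta^J_{ij}+o(1)\Big).
\]

The kernel $y_1\sigma[H_\sigma(\sigma,r)-H_\sigma(\sigma,r^*)]$ satisfies the hypothesis of Lemma \ref{lem:local} with $\varkappa=-\frac12$. Hence each ball $B_j^R$ with $j\leq J$ contributes to $T_2$ the amount
\[
\delta_j^\e\Big(\int_{B_R}\Big[\Big(\frac1{p_0+1}-\frac12\Big)V^{p_0+1}+\Big(\frac1{q_0+1}-\frac12\Big)U^{q_0+1}\Big]+o(1)\Big).
\]
The last integral equals $-E+O(R^{-1})$, by \eqref{eq:HC}. By \eqref{eq:bounds} and \eqref{eq:holder2}, the integrand of $T_2$, after integration in $y$, is at most $C\Sigma[n-\e,n+\tau]$ in absolute value. The rest of $\{x_1<\rho^+\}$ therefore contributes at most
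\[
CR^{-\tau}\sum_{j\leq J}\delta_j^\e+C\sum_{j>J}\delta_j^\e\Big(\frac{\delta_j}{D_j}\Big)^\tau\leq CR^{-\tau}\sum_{j\leq J}\delta_j^\e+C\mu^\tau\delta_J^\e .
\]
For $j\leq J$ we have $c\leq\delta_j/\delta_J\leq CJ/j$, so $\sum_{j\leq J}\delta_j^\e=(1+o(1))J\delta_J^\e$. Thus $T_2=-EJ\delta_J^\e(1+o(1))$.

At a point $x=(\rho^+,x')$, \eqref{eq:bounds} gives
\[
v\leq C\sum_j\Big(\frac{\delta_j}{D_j}\Big)^{\alpha+\e}(\ell_J+|x'|)^{-\beta}\leq C\mu^{\alpha+\e}(\ell_J+|x'|)^{-\beta}.
\]
Since $(\alpha+\e)(p+1)=p(n-2)-2+\e>n-2+\e+2\nu$, we get
\[
T_3\leq C\rho^+\mu^{n-2+\e+2\nu}\ell_J^{\e-1}\leq C\mu^{2\nu}J\delta_J^\e .
\]
This proves the second expansion.

\smallskip\noindent\textbf{Step 2. The vertical force $\cP^n_J$.}
The terms $\bar v^p\partial_n\bar v$ and $\bar u^q\partial_n\bar u$ integrate to zero, because $\bar u,\bar v$ vanish at $x_n=-1$ and as $x_n\to\infty$. By antisymmetry, $\cP^n_J=S_1+S_2+S_3$, where
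\begin{gather*}
S_1=\iint_{\cC}\big(h(y_1)-h(x_1)\big)Q(\sigma,r)\,d\pi,\qquad S_2=\iint_{\cC}(y_n-x_n)Q(\sigma,r)\,d\pi,\\
S_3=\iint_{x_1<\rho^+}\big((\Phi x)_n+(\Phi y)_n+2\big)Q(\sigma,r^*)\,d\pi .
\end{gather*}
On $\cC$, \eqref{eq:slope} gives $|h(y_1)-h(x_1)|\leq C|x-y|(\ell_J+|x-y|)^\gamma$. So \eqref{eq:cut2} with $\kappa=\gamma$ reduces $S_1$ to $\cC_{L,R}$. On $B_i^R\times B_j^R$,
\[
h(y_1)-h(x_1)=\sum_{l=i}^{j-1}\ell_l^{1+\gamma}z_l=\ell_J^\gamma(\rho_j-\rho_i)\Big(\sum_l\theta^l_{ij}(J/l)^\gamma z_l+o(1)\Big).
\]
By \eqref{eq:bond}, $S_1=EJ\delta_J^\e\ell_J^\gamma\big((\cB^\gamma z)_J+o(1)\big)$.

In $S_2$ we first replace $r$ by $|x-y|$. By the bound on $Q_r$ in \eqref{eq:H1}, the error is at most
\[
C\iint_{\cC}\frac{|x_n-y_n|}{|x-y|}\,\Omega_\gamma\,[F(x)G(y)+G(x)F(y)].
\]
The first factor is at most $1$, and is $o(1)$ on $\cC_{L,R}$. So this error is $o(J\delta_J^\e\ell_J^\gamma)$, by \eqref{eq:cut1} and \eqref{eq:cut2}. Next we replace $(f,g)$ by the pair $(\tilde f,\tilde g)$ of Proposition \ref{prop:red}(ii). By \eqref{eq:cut3}, the error is $O(\mu^\gamma J\delta_J^\e\ell_J^\gamma)$. The resulting integral is zero, since its integrand is odd under $(x_n,y_n)\mapsto(-x_n,-y_n)$.

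Finally, $|S_3|\leq C\rho^+\iint(r^*)^{1-n}F(x)G(y)$, with both points in $\Phi^{-1}(D)$. If $r^*<\frac14$, then $x_n,y_n<-\frac12$. In that region $F\leq C\sum_i\delta_i^{\beta+\e}$, and $(r^*)^{1-n}\leq C|x-y|^{1-n}$ is locally integrable. Using \eqref{eq:geom}, we obtain
\[
|S_3|\leq C\rho^+\sum_i\delta_i^{\beta+\e}\sum_j\delta_j^{\alpha+\e}\leq CJ^{2C_0\e}\e^{n-2}.
\]
On the other hand, $J\delta_J^\e\ell_J^\gamma\geq c\,\e^\gamma J^{1-\gamma-\e}$. So $S_3$ is negligible, and the third expansion follows.

\smallskip\noindent\textbf{Step 3. The dilation integral $\cP^0_j$.}
Let $\mathbf B=B(P_j,c_0\ell_j)$, $Y=x-P_j$ and $\mathcal E_j=\rho_j\delta_j^\e$. The shear is a translation on $\mathbf B$. There $f\leq CF_j$ and $v\leq C\delta_j^{-\beta}\br x_j^{2-n}$, by Lemma \ref{lem:weights}(b). Note that $\delta_j^{1+\e}=O(\mu\e\mathcal E_j)$.

Integration by parts gives
\[
-\int_{\mathbf B}v^p(Y\cdot\nabla v+a'v)x_1=\int_{\mathbf B}\Big[\Big(\frac n{p+1}-a'\Big)x_1+\frac{Y_1}{p+1}\Big]v^{p+1}-\int_{\partial\mathbf B}x_1|Y|\frac{v^{p+1}}{p+1},
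\]
and similarly for $u$. The terms containing $Y_1$ are $O(\delta_j^{1+\e})$, and the boundary terms are $O(\mu^{n-2+2\nu}\mathcal E_j)$. Moreover $a'=\frac n{p+1}$ and $b'=\frac n{q+1}+\frac{2\e}{n-\e}$. By \eqref{eq:profile}, the terms of $\cP_j^0$ containing $v^p$ and $u^q$ therefore add up to
\begin{equation}\label{eq:loc}
-\frac{2\e}{n-\e}\int_{\mathbf B}u^{q+1}x_1\,dx+o(\e\mathcal E_j)=-\e E\mathcal E_j(1+o(1)).
\end{equation}

In the terms containing $f$ and $g$, split $u$ and $v$ into the potentials of the sources inside and outside $\mathbf B$. Since $a'+b'=n-2$, the inner potentials contribute
\[
\iint_{\mathbf B\times\mathbf B}\sigma f(x)g(y)\,\big(Y(x)\cdot\nabla_x+Y(y)\cdot\nabla_y+n-2\big)K(\Phi x,\Phi y)\,dx\,dy .
\]
Applied to $H(\sigma,r)$, the operator in parentheses gives
\[
rH_r+(n-2)H+\Big(\frac{Y_1(x)}{x_1}+\frac{Y_1(y)}{y_1}\Big)\sigma H_\sigma=O\Big(\frac{|Y(x)|+|Y(y)|}{\rho_j^2}\,r^{2-n}\Big),
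\]
by \eqref{eq:H2}. Applied to the image term it gives $O(1/\rho_j)$. So the double integral is $O(\delta_j^{1+\e})+O(\delta_j^{n-2}\mathcal E_j)=o(\e\mathcal E_j)$.

It remains to consider $v^{\rm out}=\int_{\R^n\setminus\mathbf B}k_h(\cdot,y)g(y)\,dy$ and its twin. For $x\in\mathbf B$ we have $|\nabla_xk_h|\leq C(|x-y|^{1-n}+\rho_j^{-1}|x-y|^{2-n})$. Outside $\mathbf B$ we have $G_j\leq C\mu^{n+\nu}\delta_j^{-\beta-2}\br{(y-P_j)/\ell_j}^{-n-\nu}$. Using \eqref{eq:conv} and Lemma \ref{lem:weights}(b), we find
\[
v^{\rm out}+\ell_j|\nabla v^{\rm out}|\leq C\mu^{n-2}\delta_j^{-\beta}\quad\text{on }\mathbf B,
\]
and the part coming from $G_j$ is smaller by a factor $\mu^\nu$. Since $\int_{\mathbf B}|Y|F_j\leq C\mu^\nu\ell_j\delta_j^{\beta+\e}$, it follows that
\[
\int_{\mathbf B}f\,(Y\cdot\nabla v^{\rm out}+a'v^{\rm out})x_1=a\,\rho_jA\,\delta_j^{\beta+\e}\,v^{\rm out}(P_j)+o(\e\mathcal E_j).
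\]
By \eqref{eq:H2}, \eqref{eq:profile} and Lemma \ref{lem:weights}(a),
\[
v^{\rm out}(P_j)=\sum_{0<|i-j|\leq L}\frac{c_nB\,\delta_i^{\alpha+\e}}{|\rho_i-\rho_j|^{n-2}}+\mu^{n-2}\delta_j^{-\beta}\Big(o(1)+O\big(R^{-\nu/2}+\omega(L)\big)\Big).
\]
The twin term carries the factor $b$ in place of $a$. By \eqref{eq:window}, the two outer potentials contribute
\[
\e E\mathcal E_j\Big(\sum_{i\neq j}\partial_{\lambda_j}w_{ij}+o(1)\Big).
\]
Adding \eqref{eq:loc} gives the first expansion.
\end{proof}

\end{document}
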